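# Arnold and Kochergin flows have countable Lebesgue spectrum

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, over almost every interval exchange, every special flow whose roof has asymmetric logarithmic singularities has countable Lebesgue spectrum. The same holds for power singularities of every exponent. In particular, the mixing components of typical locally Hamiltonian flows with saddle loops have countable Lebesgue spectrum in every genus, although their correlations can decay as slowly as $1/\log t$.

## 1. Introduction

Let $T$ be an interval exchange transformation (IET) of $I=[0,1)$ with an irreducible permutation of at least two intervals. Rotations are the case of two intervals. Let $\Sigma=\{0=p_0<p_1<\dots<1\}$ be the set of endpoints of the exchanged intervals, and put $d(x)=\operatorname{dist}(x,\Sigma)$. We consider roofs $f\in C^2(I\setminus\Sigma)$ with $\inf f>0$, of two types.

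**(L) Asymmetric logarithmic singularities (Arnold flows).** On each $(p_{j-1},p_j)$,
$$f(x)=-C_j^+\log(x-p_{j-1})-C_j^-\log(p_j-x)+f_0(x),$$
where $C_j^\pm\ge0$, $|f_0''|\le C/d$, and $\kappa:=\sum_j(C_j^--C_j^+)\ne0$.

**(P) Power singularities (Kochergin flows).** For some $0<\gamma<1$, we have $-C\le f''\le Cd^{-2-\gamma}$ everywhere, and $f''\ge cd^{-2-\gamma}$, with $c>0$, on a one-sided neighbourhood of some point of $\Sigma$.

**Theorem 1.** *There is a set of IETs of full Lebesgue measure such that, for every $T$ in this set and every roof $f$ of type (L) or (P), the special flow over $T$ under $f$ has Lebesgue spectrum of countably infinite multiplicity on the orthogonal complement of the constants.*

**Corollary 2.** *Consider locally Hamiltonian flows on a compact orientable surface of any genus.*

1. *In the open dense set of Morse closed 1-forms with a saddle loop homologous to zero constructed in [R, §3], almost every form, for Katok's measure class, induces a flow with countable Lebesgue spectrum on every minimal component.*
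2. *Suppose that a minimal flow has only saddles with local Hamiltonians $\operatorname{Im}\zeta^n$, $n\ge2$, and that at least one has $n\ge3$. If its Poincaré map lies in the full-measure set of Theorem 1, the flow has countable Lebesgue spectrum.*

### Previous results

For type (L), mixing was proved by Sinai–Khanin [SK], Ulcigrai [U] and Ravotti [R]. Ravotti bounded correlations by a negative power of $\log t$. Lorenzo-Laguno [LL] proved lower bounds of order $1/\log t$ along subsequences for typical Arnold flows on the torus. The spectral type is the subject of [FK, Question 35]. As recorded in [FKU], no result on it was known, even in genus one, and it was unclear whether to expect singular or absolutely continuous spectrum.

For power singularities, mixing is due to Kochergin [Ko]. Fayad, Forni and Kanigowski [FFK] proved countable Lebesgue spectrum over almost every rotation, for one singularity with $\gamma$ close to $1$. Their method uses square-integrability of correlations and requires at least $\gamma>1/2$. The general problem is [KL, Question 8].

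Theorem 1 answers both questions for almost every base. Frączek, Kanigowski and Ulcigrai [FKU] proved that typical minimal flows with only simple saddles have singular spectrum. Corollary 2(1) settles the complementary open class of Morse flows, with the opposite answer.

### Method

We do not estimate individual correlations. We estimate the gradient of the Poisson extension $u(\lambda+iy)$ of a spectral measure in $L^1(d\lambda)$. This gradient is an integral, over points $x$, of a product of two exponential sums, one over the past of $x$ and one over its future. The large sieve bounds this product for every $x$, so an exceptional set of points costs only its measure.

For type (P) this gives $\|y\nabla u\|_1\le Cy^c$, which suffices. For type (L), a commutator identity gives roughly $1/\log(1/y)$. This just fails to be summable over dyadic scales, but it is square summable. To use square summability, we prove that the exponential sums cannot concentrate on very high peaks.

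The commutator idea goes back to Mourre [Mou]; see [Ti, FU] for related arguments for parabolic flows. The bound on peaks follows the Halász–Montgomery large-values method [Mon]. Obtaining multiplicity from functions supported on thin towers is an idea from [FFK]. Our Diophantine condition is in the spirit of [U].

### Conventions

Rescale time so that $f\ge1$. Birkhoff sums are denoted by $S_n$. For $n\in\mathbb Z$ write $x_n=T^nx$ and $t_n=S_nf(x)$, so that $t_0=0$ and $t_{n+1}-t_n=f(x_n)$. We ignore the finitely many orbits meeting $\Sigma$.

Throughout, $\Lambda$ is an arbitrary compact interval in $\mathbb R\setminus\{0\}$, which we enlarge slightly when needed. The norm $\|\cdot\|_{p,\Lambda}$ is that of $L^p(\Lambda,d\lambda)$. For large $N$ put
$$L=\log N,\qquad m=\log L,\qquad Q=\exp(m^{1/4}),\qquad \rho=\exp(m^3)/N .$$
Every fixed power of $m$ is $o(Q)$, and $Q=L^{o(1)}$.

## 2. The Diophantine condition

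Consider a sequence of Rauzy–Veech induction times, called *levels*. At level $k$, the map $T$ is induced on an interval $I^{(k)}$ with left endpoint $0$. Let $I^{(k)}_\nu$ be the exchanged intervals, $h^{(k)}_\nu$ their return times, and $h_k=\min_\nu h^{(k)}_\nu$. The intervals $T^iI^{(k)}_\nu$, $0\le i<h_\nu^{(k)}$, are the *floors* of tower $\nu$. The floors of level $k$ partition $I$, and their interiors avoid $\Sigma$.

Call $T$ *admissible* if levels can be chosen so that the following hold, with uniform constants and some $\vartheta<1$, $c_0>0$.

* **(D1)** $h_\nu^{(k)}\asymp h_k$, $|I^{(k)}_\nu|\asymp1/h_k$, and $h_{k+1}\ge2h_k$.
* **(D2)** For $j<k$, each floor $B$ of level $j$ contains $h^{(k)}_\nu|B|(1+O(\vartheta^{k-j}))$ floors of tower $\nu$ of level $k$.
* **(D3)** The induced map translates $I_1^{(k)}$ by a number $\delta$ with $c/h_k\le\delta\le|I^{(k)}_1|/9$. Every interval of length $C/h_k$ in $I$ contains a floor of this first tower.
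* **(D4)** $\sum_{k\le K}(h_{k+1}/h_k)^{c_0}=O(K)$.

**Lemma 3.** *Almost every IET is admissible.*

*Proof.* We use the following result of Avila, Gouëzel and Yoccoz [AGY, §4; definitions in §2.1]. Each Rauzy diagram contains a loop $\gamma_*$ with positive matrix $P$ and the following property. On the simplex $\Xi$ of normalized lengths whose path starts with $\gamma_*$, an acceleration $\mathcal T$ of the induction is a uniformly expanding Markov map with full branches and bounded distortion. Each branch follows a path starting with $\gamma_*$. If $e^{-\mathsf r}$ is the length of the induced interval, then $\mathsf r$ has uniformly bounded oscillation on branches, and $\int e^{c\mathsf r}<\infty$ for some $c>0$. The map $\mathcal T$ has an ergodic invariant density bounded above and below.

Following $\gamma_*$ maps $\Xi$ onto the whole simplex. So there is a cylinder $\Xi'$ of $\mathcal T$ on which, after $\gamma_*$, all normalized lengths are bounded below and the first exceeds $0.9$.

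By bounded distortion, the return time to $\Xi'$ has exponential tails, and $\int\exp(c\sum_{i<j}\mathsf r\circ\mathcal T^i)\le C^j$. By Hölder's inequality, the sum $\mathsf r'$ of $\mathsf r$ up to the first return to $\Xi'$ satisfies $\int_{\Xi'}e^{c_0\mathsf r'}<\infty$ for some $c_0>0$.

Almost every IET enters $\Xi$, by Veech's ergodicity theorem for the induction. Let level $k$ be the end of the copy of $\gamma_*$ following the $k$-th visit to $\Xi'$. The matrix between consecutive levels ends with $P$. It is therefore positive, it balances the heights, and it contracts the Hilbert metric by a fixed factor. Together with $\sum_\nu h_\nu^{(k)}|I_\nu^{(k)}|=1$, this gives (D1).

The columns of the matrix from level $j$ to level $k$ are within Hilbert distance $O(\vartheta^{k-j})$ of the length vector of level $j$. Pairing with the height vector of level $j$ fixes their normalization and gives (D2).

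By irreducibility, the translation of the first interval is a nonempty sum of the other lengths. Each floor just before $\gamma_*$ has length $O(1/h_k)$ and contains a floor of every tower of level $k$. This gives (D3). Finally, $h_{k+1}/h_k\le Ce^{\mathsf r'}$, so (D4) follows from Birkhoff's theorem. ∎

From now on $T$ is admissible.

**Lemma 4.** *For large $N$, all $s\ge N/L^4$ and all intervals $B\subset I$,*
$$\sup_x\big|s^{-1}S_s1_B(x)-|B|\big|\le CL^{-2}(|B|+\rho).\tag{1}$$
*If $\phi$ is locally Lipschitz on $I\setminus\Sigma$, with $|\phi|\le C/d$ and $|\phi'|\le C/d^2$, then*
$$\sup_x\Big|s^{-1}S_s(\phi1_{d\ge\rho})(x)-\int_{d\ge\rho}\phi\Big|\le C/L.\tag{2}$$

*Proof.* Take $k$ maximal with $h_k\le N/L^6$. Then $k=O(L)$, and (D4) gives $h_{i+1}/h_i\le L^C$ for $i\le k$. Choose $j=k-O(m)$ with $\vartheta^{k-j}\le L^{-2}$. Then $1/h_j\le e^{Cm^2}/N\le\rho L^{-2}$.

Approximate $B$ from inside and outside by floors of level $j$. By (D2), a complete passage through tower $\nu$ of level $k$ visits $B$ exactly $h_\nu^{(k)}(|B|+O(1/h_j))(1+O(L^{-2}))$ times. An orbit segment consists of complete passages and at most two partial ones, and $h_k\le sL^{-2}$. This proves (1).

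For (2), cut each component of $\{d\ge\rho\}$ in half. On a half $[p+\rho,p+a]$, with $p\in\Sigma$, write
$$\phi=\phi(p+a)1_{[p+\rho,p+a]}-\int_\rho^a\phi'(p+\xi)1_{[p+\rho,p+\xi]}\,d\xi,$$
and argue symmetrically on the other halves. By (1) the total error is $O(L^{-2}\log(1/\rho))$. ∎

In particular $T$ is ergodic, and orbit segments of length $n$ are $n^{-1+o(1)}$-dense.

Call $N$ *good* if for each $s\in[N/L^2,N]$ there is a level with $s\le h_k\le Qs$, and *bad* otherwise.

**Lemma 5.** *The integral of $m^3\,dL/L$ over the large values of $L$ for which $N=e^L$ is bad is finite.*

*Proof.* Let $L\in[L_1,2L_1]$, and let $m_1,Q_1$ correspond to $L_1$. If $N$ is bad, some $k=O(L_1)$ satisfies $h_{k+1}/h_k>Q_1$ and $\log h_k\le L\le\log h_{k+1}+2m$. By (D4), there are $O(L_1Q_1^{-c_0})$ such $k$, and each accounts for an interval of length $O(m_1)$. So this range contributes $O(m_1^4Q_1^{-c_0})$, which is summable over $L_1=2^j$. ∎

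## 3. Reduction to an estimate for a harmonic function

We use the large sieve in the following elementary form.

**Lemma 6.** *If each unit interval contains $O(1)$ of the real numbers $s_n$, then*
$$\Big\|\sum c_ne^{i\lambda s_n}\Big\|_{2,\Lambda}\le C\|c\|_{\ell^2}.$$
*Moving each $s_n$ by at most $\varepsilon\le1$ changes the sum by at most $C\varepsilon\|c\|_{\ell^2}$ in this norm.*

*Proof.* Majorize $1_\Lambda$ by a nonnegative function with compactly supported Fourier transform, and expand the square. For the second assertion, interpolate linearly, differentiate, and apply the first. ∎

For $\psi\in C^1_c(0,1)$ and $z=\lambda+iy$ with $y>0$, put
$$V_z(x)=\sum_{n\ge0}e^{izt_n}\psi(x_n),\qquad F(z)=\int V_z\bar\psi\,dx,\qquad u=2\operatorname{Re}F-\|\psi\|_2^2 .$$
Since $\psi=V_z-e^{izf}V_z\circ T$,
$$u(z)=\|V_z\|_2^2-\|V_z-\psi\|_2^2=\int(1-e^{-2yf})\,|V_z\circ T|^2dx.\tag{3}$$
So, for $\psi\neq0$, the function $u$ is positive and harmonic. Hence $2y|F'|=y|\nabla u|\le Cu$. Also
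$$u(\lambda+iy)=\sum_{n\in\mathbb Z}\int e^{i\lambda t_n-y|t_n|}\psi(x_n)\overline{\psi(x)}\,dx.\tag{4}$$
Integrate (4) against a translated Fejér kernel with Fourier support in $(-1,1)$. Only $n=0$ survives, so
$$\int_a^{a+1}u(\lambda+iy)\,d\lambda\le C\|\psi\|_2^2\qquad\text{for all }a,y.\tag{5}$$
Thus $u$ is the Poisson integral of a positive measure $\sigma_\psi$ satisfying the same bound on unit intervals.

For $\beta\in C_c^\infty(0,1)$, the observable $\psi(x)\beta(s)$ on the special flow has correlation function
$$t\mapsto\sum_n\iint\psi(x_n)\overline{\psi(x)}\,\beta(s+t-t_n)\overline{\beta(s)}\,ds\,dx.$$
Comparison with (4) shows that its spectral measure is $(2\pi)^{-1}|\hat\beta|^2\sigma_\psi$, with matching sign conventions.

For $0<y\le y_0\le1$ define
$$u^*(\lambda,y)=\sup_{y\le y'\le y_0}u(\lambda+iy'),\qquad \mathcal D(y_0)=\int_0^{y_0}\!\!\int_\Lambda\frac{y|\nabla u|^2}{u^*}\,d\lambda\,dy .$$

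**Lemma 7.** *Let $\Lambda_0$ be a compact interval in the interior of $\Lambda$. If $\mathcal D(y_0)\le1$, then $\sigma_\psi$ is absolutely continuous on $\Lambda_0$. Moreover, for $0<\epsilon\le1/2$,*
$$\Big\|\frac{d\sigma_\psi}{d\lambda}-u(\cdot+i\epsilon y_0)\Big\|_{1,\Lambda_0}\le C\big(\sqrt{\mathcal D(y_0)}+\sqrt{y_0}+\epsilon\big),$$
*where $C$ depends only on $\Lambda_0$, $\Lambda$ and $\|\psi\|_2$.*

*Proof.* We use the square-function characterization of $H^1$ [FS]: if $w$ is harmonic in the upper half-plane and tends to $0$ as $y\to\infty$, then
$$\big\|\sup_y|w|\big\|_{L^1(\mathbb R)}\le C\Big\|\Big(\int_0^\infty y|\nabla w|^2dy\Big)^{1/2}\Big\|_{L^1(\mathbb R)}.$$

Take a smooth $\eta$ supported in $\Lambda$, with $0\le\eta\le1$ and $\eta=1$ on $\Lambda_0$. Let $U$ be the Poisson integral of $\eta\sigma_\psi$. For $y\le1$,
$$\frac{y\min(|t|,1)}{t^2+y^2}\le\sqrt y\,\min(|t|^{-1/2},t^{-2}).$$
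With (5), this gives
$$|U-\eta u|+y|\nabla U-\eta\nabla u|\le\sqrt y\,E(\lambda),\qquad\|E\|_1\le C.\tag{6}$$

For $0<\tau<\epsilon y_0$ let $w(z)=U(z+i\tau)-U(z+i\epsilon y_0)$, and let $Z=\|\eta u^*(\cdot,\tau)\|_1<\infty$. By (6) and Cauchy–Schwarz, the range $y\le y_0/2$ contributes at most $C(\sqrt{Z\mathcal D}+\sqrt{y_0})$ to the norm of the square function of $w$. For $y\ge y_0/2$, positivity of $U$ gives $y|\nabla w|\le C\epsilon(y_0/y)U$. By Harnack's inequality on dyadic ranges of $y$, this range contributes $O(\epsilon)$. Hence
$$\big\|\sup_y|w|\big\|_1\le C(\sqrt{Z\mathcal D}+\sqrt{y_0}+\epsilon).\tag{7}$$

Take $\epsilon=1/2$. By (6) and Harnack's inequality,
$$\eta u^*(\lambda,\tau)\le\sup_y|w|+CU(\lambda+iy_0)+E(\lambda).$$
Thus $Z\le C\sqrt Z+C$, so $Z\le C$ uniformly in $\tau$. The functions $\eta u(\cdot+iy)$, $y\le y_0$, therefore have an integrable majorant, and $\eta\sigma_\psi$ is absolutely continuous. Letting $\tau\to0$ in (7) and using (6) gives the estimate. ∎

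Say that $\psi$ has *scale $M_0\ge1$ and constant $A$* if, for some $\alpha\le1$:

* $\psi$ is supported in $(0,\alpha)$;
* every return time to $[0,2\alpha)\cap I$ is at least $M_0$;
* $|\psi|+|\psi'|/M_0\le A\sqrt{M_0}$.

Every $\psi\in C_c^1(0,1)$ has scale $1$ with some constant. In general $\alpha\le1/M_0$ by Kac's lemma, so
$$\|\psi\|_2\le A,\qquad\|\psi'\|_1\le A\sqrt{M_0},\qquad S_n\big(|\psi|^2+|\psi'|^2/M_0^2\big)\le2A^2n\quad(n\ge M_0).\tag{8}$$

**Proposition 8.** *Let $f$ be of type (L) or (P), and fix $A$ and $\Lambda$. Then $\mathcal D(1/N_0)\to0$ as $N_0\to\infty$, uniformly over all $\psi$ of scale $M_0\le N_0$ and constant $A$.*

*Proof of Theorem 1 from Proposition 8.* By Lemma 7, every $\sigma_\psi$ is absolutely continuous off $0$. The observables $\psi(x)\beta(s)$ and their flow translates span a dense subspace, and the flow is ergodic. So the spectrum on the complement of the constants is absolutely continuous.

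Choose $\alpha_0>0$ with $2\alpha_0/h_k\le|I^{(k)}|$ for all $k$. For $\psi_0\in C^1_c(0,\alpha_0)$, put $\psi^{(k)}(x)=\sqrt{h_k}\,\psi_0(h_kx)$. Fix $\epsilon$. For large $k$, this function has scale $N_0=\epsilon^2h_k$, with a constant independent of $k$. Returns to its support take at least $h_k$ steps, so (4) gives
$$\big|u(\lambda+i\epsilon/N_0)-\|\psi_0\|_2^2\big|\le2\|\psi_0\|_1\|\psi_0\|_\infty\sum_{j\ge1}e^{-j/\epsilon}.$$
Apply Proposition 8 and Lemma 7, let $k\to\infty$, and then let $\epsilon\to0$. The density of $\sigma_{\psi^{(k)}}$ converges to the constant $\|\psi_0\|_2^2$ in $L^1(\Lambda_0)$.

Now take any finite orthonormal family of profiles $\psi_0$, and a fixed $\beta\neq0$. By polarization, the matrix of spectral densities of the corresponding observables converges in $L^1(\Lambda_0)$ to $(2\pi)^{-1}|\hat\beta|^2\,\mathrm{Id}$. The multiplicity function is almost everywhere at least the rank of each such matrix, and $\hat\beta$ has isolated zeros. Hence the multiplicity is infinite Lebesgue-almost everywhere. ∎

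The rest of the proof establishes Proposition 8. Constants may depend on $T,f,\Lambda,A$, but not on $\psi$ or $M_0$. We take $N\ge M_0$ large and $z=\lambda+i/N$. Then
$$\mathcal D(1/N_0)=\int_{\log N_0}^\infty\mathcal E(N)\,dL,\qquad \mathcal E(N):=\int_\Lambda\frac{|N^{-1}\nabla u|^2}{u^*}\,d\lambda\le\frac CN\|F'\|_{1,\Lambda}.\tag{9}$$

## 4. Power singularities

**Proposition 9.** *For $f$ of type (P), there is $c>0$ with $\|F'\|_{1,\Lambda}\le CN^{1-c}$.*

By (9), this proves Proposition 8 for type (P).

*Proof.* Differentiate $F$, expand $t_n=\sum_{j<n}f(x_j)$, and change variables. This gives
$$F'(z)=i\int fG\,dx,\qquad G(x)=\sum_{a\le0<b}e^{iz(t_b-t_a)}\overline{\psi(x_a)}\psi(x_b).$$
The function $G(x)$ is a product of a sum over $a$ and a sum over $b$. By Lemma 6 and (8), $\|G(x)\|_{1,\Lambda}\le CN$ for every $x$.

Fix a small $\varepsilon>0$ and put
$$N_1=N^{1+\varepsilon},\quad\delta=N^{-1-2\varepsilon},\quad r=N^{-1-2\gamma/3},\quad\Theta=N^{1+3\gamma/4},\quad R=N\Theta^{-\frac1{1+\gamma}}=N^{\frac{\gamma}{4+4\gamma}}.$$
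Because of the exponential damping, we may restrict $G$ to $|a|,b\le N_1$. Let $k_r(\xi)=r^{-1}k(\xi/r)$, where $k$ is a smooth probability density supported in $[-1,1]$. Extending $fG$ by zero outside $I$, we have
$$\int fG=\iint(fG)(x+\xi)\,k_r(\xi)\,d\xi\,dx .$$

*Exceptional points.* Call $x\in I$ *regular* if $d(x)\ge N^{-\varepsilon}$ and $\sum_{|n|\le N_1}d(x_n)^{-2-\gamma}\le\delta^{-2-\gamma}$. A union bound and Markov's inequality bound the measure of the other relevant $x$ by
$$CN^{-\varepsilon}+CN_1\delta+CN_1\delta^{2+\gamma}\int_{d\ge\delta}d^{-2-\gamma}\le CN^{-\varepsilon}.$$
Since $f\in L^p$ for some $p>1$, they contribute $O(N^{1-c\varepsilon})$ to $\|F'\|_{1,\Lambda}$.

*Linearization.* Let $x$ be regular, $|\xi|\le r$ and $|n|\le N_1$. Write $t_n'=S_nf'(x)$. Then $T^n(x+\xi)=x_n+\xi$, and
$$|S_nf(x+\xi)-t_n-\xi t_n'|\le Cr^2\delta^{-2-\gamma}=N^{-\gamma/3+O(\varepsilon)}.$$
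Also $f(x)\le CN^\varepsilon$, $|f(x+\xi)-f(x)|\le CrN^{2\varepsilon}$, and $rM_0\le N^{-2\gamma/3}$. By Lemma 6 and (8), up to an error $N^{1-\gamma/3+O(\varepsilon)}$ in $L^1(\Lambda)$ we may replace $(fG)(x+\xi)$ by
$$f(x)\sum_{a,b}e^{iz(t_b-t_a+\xi(t_b'-t_a'))}\,\overline{\psi(x_a)}\psi(x_b).$$

Put $j(n)=\lfloor t_n'/\Theta\rfloor$. If $|j(a)-j(b)|\ge2$, then $r|t_b'-t_a'|\ge N^{\gamma/12}$. Repeated integration by parts against $k_r$ shows that these terms are smaller than any power of $N$.

For fixed values of $j(a)$ and $j(b)$, the remaining sum is again a product. Let $n_j^+=\sum_{j(b)=j}|\psi(x_b)|^2$ and $n_j^-=\sum_{j(a)=j}|\psi(x_a)|^2$. By Lemma 6 and Cauchy–Schwarz, the remaining terms have $L^1(\Lambda)$ norm at most
$$CN^\varepsilon\sum_{|j-j'|\le1}\sqrt{n_j^+n_{j'}^-}\le CN^\varepsilon\sqrt{\mathcal N(x)\mathcal P(x)}.\tag{10}$$
Here $\mathcal N(x)$ is the number of values taken by $j(b)$, and
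$$\mathcal P(x)=\sum_{a,b}|\psi(x_a)\psi(x_b)|^2\,1_{|t_b'-t_a'|\le2\Theta}.$$

*The mean of $\mathcal N$.* Cut the time axis each time $t_b'$ has moved by at least $\Theta$ since the previous cut. This shows that $\mathcal N\le C+C\sum_{0\le n\le N_1}\min(1,|f'(x_n)|/\Theta)$. Since $|f'|\le Cd^{-1-\gamma}$, we get $\int\mathcal N\le CN^\varepsilon R$.

*The mean of $\mathcal P$.* By invariance of Lebesgue measure,
$$\int\mathcal P\le\sum_{M_0\le n\le2N_1}n\int|\psi|^2\,|\psi\circ T^n|^2\,1_{|S_nf'|\le2\Theta}.$$
Bounded values of $n$ contribute $O(1)$. For large $n$, hypothesis (P) and the density of orbits give $S_nf''\ge n^{2+\gamma-\varepsilon}$ everywhere.

Consider $n\in[n_0,2n_0)$ with $n_0\ge M_0$. The points of $\bigcup_{0\le i<2n_0}T^{-i}\Sigma$ cut $(0,\alpha)$ into $O(n_0/M_0)$ intervals. For each such interval $B$, the set $T^nB$ meets $(0,\alpha)$ for only $O(n_0/M_0)$ values of $n$. For each of these, convexity gives $|\{x\in B:|S_nf'|\le2\Theta\}|\le C\Theta n_0^{-2-\gamma+\varepsilon}$. So this range contributes at most
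$$CM_0^2\,n_0\,(n_0/M_0)^2\,\Theta n_0^{-2-\gamma+\varepsilon}=C\Theta n_0^{1-\gamma+\varepsilon}.$$
Summing over dyadic $n_0$ gives $\int\mathcal P\le N^{2+O(\varepsilon)}R^{-1-\gamma}$.

The integral of (10) is therefore at most $N^{1+O(\varepsilon)}R^{-\gamma/2}$. Taking $\varepsilon$ small in terms of $\gamma$ finishes the proof. ∎

## 5. Logarithmic singularities: a commutator estimate

In §§5–7, $f$ is of type (L). Put
$$\kappa_N=\int_{d\ge\rho}f'=\kappa\log(1/\rho)+O(1).$$
The asymmetry gives $|\kappa_N|\asymp L$.

Take a smooth $\chi:I\to[0,1]$ that vanishes where $d\le1/(NL^2)$, equals $1$ where $d\ge2/(NL^2)$, and satisfies $\|\chi'\|_1\le C$. Write $\chi_{a,b}=\prod_{a\le j<b}\chi(x_j)$ and
$$v^+(x)=\sum_{b>0}\chi_{1,b}\,e^{izt_b}\psi(x_b),\qquad v^-(x)=\sum_{a\le0}\chi_{a,0}\,e^{-izt_a}\overline{\psi(x_a)}.$$
By Lemma 6 and (8),
$$\|v^\pm(x)\|_{2,\Lambda}\le C\sqrt N\quad\text{for every }x.\tag{11}$$

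**Proposition 10.** *There is a positive measure $\mu$ on $I$, independent of $\lambda$ and of mass $O(m^3)$, such that*
$$\frac{|F'(z)|}N\le\frac C{LN}\int|v^+v^-|\,d\mu+e(\lambda),\qquad\|e\|_{1,\Lambda}\le C\big(L^{-2}+L^{-1}\sqrt{M_0/N}\big).$$
*In particular, $N^{-1}\|F'\|_{1,\Lambda}\le Cm^3/L$.*

*Proof.* *Cutting off the singularities.* Let
$$\tilde F(z)=\sum_{n\ge0}\int\chi_{0,n}\,e^{izt_n}\psi(x_n)\overline{\psi(x)}\,dx.$$
Since $1-\chi_{0,n}=\sum_{j<n}\chi_{0,j}(1-\chi(x_j))$,
$$F-\tilde F=\int(1-\chi)\,v^-\sum_{b>0}e^{izt_b}\psi(x_b)\,dx.$$
This has $L^1(\Lambda)$ norm $O(L^{-2})$ on every line $\operatorname{Im}z\in[1/(2N),2/N]$. Cauchy's formula gives $N^{-1}\|F'-\tilde F'\|_{1,\Lambda}=O(L^{-2})$. So it suffices to treat $\tilde F'$. As in §4,
$$\tilde F'=i\int fG,\qquad\text{where now }\quad G=\chi v^+v^-=\sum_{a\le0<b}\chi_{a,b}\,e^{iz(t_b-t_a)}\overline{\psi(x_a)}\psi(x_b).$$

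*The commutator identity.* Each integrand in the definition of $\tilde F$ belongs to $C^1_c(0,1)$, so its $x$-derivative has integral zero. Summing over $n$ gives
$$iz\int f'G+\int\chi'v^+v^-=-\int\psi'v^--\int\overline{\psi'}\,(\psi+\chi v^+).\tag{12}$$
By (8) and (11), the right side has $L^1(\Lambda)$ norm $O(\sqrt{M_0N})$.

*Replacing $f'$ by a multiple of $f$.* Let $c_N=\kappa_N/\int_{d\ge\rho}f$, so that $|c_N|\asymp L$. The function $\phi=(f'-c_Nf)1_{d\ge\rho}$ has mean zero. With $s=\lceil N/L^4\rceil$, estimate (2) gives
$$|S_s\phi|\le Cs,\qquad S_s|\phi|\le CLs.$$

For $0\le j<s$, the difference $G(x_j)-G(x)$ is the sum over $0<a\le j<b$ minus the sum over $a\le0<b\le j$. Each is a product of a long sum and a sum over $(0,j]$. Lemma 6 gives
$$\|G(x_j)-G(x)\|_{1,\Lambda}\le C\sqrt N\Big(\sum_{0<n\le s}|\psi(x_n)|^2\Big)^{1/2}.$$
The last factor has integral at most $A\sqrt s$ in $x$. By invariance of Lebesgue measure,
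$$\int\phi G-\int\frac{S_s\phi}s\,G=\frac1s\sum_{j<s}\int\phi(x_j)\big(G(x_j)-G(x)\big)\,dx.\tag{13}$$
So (13) has $L^1(\Lambda)$ norm at most $CL\sqrt{Ns}\le CN/L$.

Finally,
$$c_N\int fG=\int f'G-\int\phi G-\int_{d<\rho}(f'-c_Nf)G.$$
Use (12), (13) and $|z|\ge c$, and set
$$d\mu=\big(1+|\chi'|+\chi|f'-c_Nf|1_{d<\rho}\big)\,dx.$$
Its mass is $O(\log(\rho NL^2))=O(m^3)$. ∎

## 6. Exponential sums do not concentrate

Put
$$\Psi_K(x,\lambda)=\sum_{0\le n<K}e^{i\lambda t_n}\psi(x_n).$$

**Proposition 11.** *Let $N$ be large and good, with $N\ge N_0L^2$ and $N_0\ge M_0$. Define $u^*$ using $y_0=1/N_0$. For a suitable constant $C_1$, let $\tau(\lambda)=C_1Q^{-1}\sqrt{NL\,u^*(\lambda,1/N)}$. Then, for every $x$ and every $K\le N$,*
$$\big\|(|\Psi_K(x,\cdot)|-\tau)_+\big\|_{2,\Lambda}\le C\sqrt N/Q.$$

We will write $\Psi_K$, approximately, as the pairing of a function that varies slowly in $\lambda$ with an explicit function carried by the orbit. We then bound the Gram kernel of these explicit functions.

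Throughout this section $N$ is good, and $x$ and $K$ are fixed. Set
$$J=\lfloor m^{1/3}\rfloor,\quad H=e^{\sqrt m},\quad\ell=H^{J+1},\quad r=\ell/N,\quad M=\lfloor1/(rLQ)\rfloor.$$
Both $H$ and $e^{J}$ eventually exceed any fixed power of $Q$, while $\ell=L^{o(1)}$. In particular $N/L^2\le M\le N/L$.

### 6.1. Birkhoff sums

Let $N/L^2\le s\le N$, $d_s=\min_{0\le j<s}d\circ T^j$, and $\bar f=\int f$. At every point of $I$,
$$S_s1_B\le C(1+Qs|B|)\quad\text{for every interval }B,\tag{14}$$
$$|S_sf'-\kappa_Ns|\le C(sQ^2+1/d_s),\qquad S_s|f'|\le C(sL+1/d_s),\tag{15}$$
$$|S_sf-\bar fs|\le Cs/L\quad\text{if }d_s\ge N^{-2}.\tag{16}$$

For (14), choose $s\le h_k\le Qs$. Each floor of level $k$ is visited at most once, and $B$ meets $O(1+h_k|B|)$ floors.

For (15) and (16), apply (2) to $f'$, $1/d$ and $f$. It remains to count visits to $\{d<\rho\}$. By (14) and a dyadic decomposition, they contribute $O(1/d_s+Qsm^3)$ to $S_s(1/d)$. If $d_s\ge N^{-2}$, they contribute $O(Qe^{m^3}L)$ to $S_sf$.

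Define
$$\Omega=\{(n,n'):0\le n,n'<K,\ |x_{n'}-x_n|\le r\}.$$
By (14), each index belongs to $O(Q\ell)$ pairs, so $|\Omega|\le CNQ\ell$. For $|\Delta|\le r$, let $\Omega_\Delta$ be the set of pairs in $\Omega$ with $x_{n'}-x_n=\Delta$, and put
$$\Gamma_\Delta(\lambda,\lambda')=\sum_{\Omega_\Delta}e^{i\lambda t_n-i\lambda't_{n'}}.$$
Only finitely many $\Delta$ occur. In the next two lemmas, $\lambda\in\Lambda$ and $|\lambda'-\lambda|\le1/M$.

### 6.2. Cancellation from shear

Call $\Delta$ *resonant* for $(\lambda,\lambda')$ if
$$\omega:=(\lambda-\lambda')\bar f-\lambda\kappa_N\Delta\quad\text{satisfies}\quad|\omega|\le\sqrt L/N.$$

**Lemma 12.** *The sum of $|\Gamma_\Delta(\lambda,\lambda')|$ over nonresonant $\Delta$ is at most $NL^{-1/5}$.*

*Proof.* Let $\bar s=\lceil4N/\sqrt L\rceil$. Call a pair *exceptional* if $\max(n,n')\ge K-\bar s$ or $d_{\bar s}(x_n)<L^{1/4}/N$. By (14), the latter happens for $O(\bar sQL^{1/4})$ indices. So there are at most $NL^{-1/4+o(1)}$ exceptional pairs.

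Fix a nonresonant $\Delta$, and let $s$ be the integer nearest to $\pi/|\omega|$. Since $|\omega|\le C/M$, we have $N/L^2\le s\le\bar s$. The shift $(n,n')\mapsto(n+s,n'+s)$ maps the nonexceptional pairs of $\Omega_\Delta$ injectively into $\Omega_\Delta$. By (15) and (16), it changes the phase by
$$\lambda S_sf(x_n)-\lambda'S_sf(x_n+\Delta)=s\omega+O\Big(\frac s{ML}+rsQ^2+rNL^{-1/4}\Big)=\pm\pi+O(L^{-1/4+o(1)}).$$
Evaluate $\Gamma_\Delta$ once over the nonexceptional pairs and once over their shifts, and add the two expressions. This bounds $|\Gamma_\Delta|$ by the number of exceptional pairs in $\Omega_\Delta$ plus $L^{-1/4+o(1)}|\Omega_\Delta|$. Sum over $\Delta$. ∎

### 6.3. Cancellation from curvature

**Lemma 13.** $\displaystyle\sum_\Delta\max_{|\lambda'-\lambda|\le1/M}|\Gamma_\Delta(\lambda,\lambda')|\le N\ell\,Q^{-10}.$

*Proof.* Choose maximizers $\lambda_\Delta$ and unimodular numbers $\epsilon_\Delta$ so that the left side equals $\sum_\Omega\mathbf e$, where
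$$\mathbf e(n,n')=\epsilon_\Delta\, e^{i\lambda t_n-i\lambda_\Delta t_{n'}},\qquad\Delta=x_{n'}-x_n.$$
For all other real $\Delta$, set $\lambda_\Delta=\lambda$ and $\epsilon_\Delta=1$. We gain a constant factor at each of $J$ scales.

*One scale.* Take a level whose first tower has height $q\in[N/L^2,N]$. Let $\delta\asymp1/q$ be the translation in (D3). For $p=0,1,2$ define the disjoint sets
$$Y^p=\bigcup_{0\le j<q}T^j\big[(p+1)\delta,(p+2)\delta\big),\qquad Z^p=Y^p\times Y^p.$$
Then $T^q$ is translation by $\delta$ on $Y^0\cup Y^1$, and it maps $Y^0$ onto $Y^1$ and $Y^1$ onto $Y^2$.

The first $q$ iterates of a point of $Y^0\cup Y^1$ visit each floor of the tower once, at distance at least $\delta$ from its ends. Along them, $\sum d^{-2}\le Cq^2$ and $\sum d^{-1}\le Cq\log q$. By (D3), one iterate lies within $C/q$ of a point of $\Sigma$, on a side whose coefficient $C_j^\pm$ is positive. Since $f''\ge-C/d$ everywhere, we obtain on $Y^0\cup Y^1$, using also (15),
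$$S_qf''\asymp q^2,\qquad|S_qf'-\kappa_Nq|\le CqQ^2.\tag{17}$$

Define a permutation $\pi$ of $\mathbb Z^2$ as follows. It adds $(q,q)$ to $(n,n')$ if $(x_n,x_{n'})\in Z^0\cup Z^1$. It subtracts $(2q,2q)$ if $(x_n,x_{n'})\in Z^2$. It fixes all other pairs. Then $\pi^3=\mathrm{id}$. Moreover $\pi$ moves $x_n$ and $x_{n'}$ by the same amount, at most $2\delta$, and so preserves $\Delta$.

For $(\xi,\xi')\in Z^0$ and $p=0,1,2$, put
$$\Phi_p=\lambda S_{pq}f(\xi)-\lambda_{\xi'-\xi}S_{pq}f(\xi'),\qquad w(\xi+p\delta,\xi'+p\delta)=\tfrac13e^{-i\Phi_p}\big(1+e^{i\Phi_1}+e^{i\Phi_2}\big).$$
Set $w=1$ outside $Z^0\cup Z^1\cup Z^2$. Then $|w|\le1$, and
$$\tfrac13\sum_{p=0}^2\mathbf e\circ\pi^p(n,n')=\mathbf e(n,n')\,w(x_n,x_{n'}).\tag{18}$$

The function $w$ has two further properties.

**(a)** *In the direction $(1,1)$, $w$ is $CqQ^2$-Lipschitz as long as neither coordinate crosses an endpoint of an interval of some $Y^p$.* Indeed, $\lambda_\Delta$ is constant in this direction. By (17), the derivative of $\Phi_p$ is $O(|\lambda-\lambda_\Delta|Lq+qQ^2)=O(qQ^2)$.

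**(b)** *For each $\xi\in Y^0$, every interval of $Y^0$ contains a subinterval of length at least $c/q$ on which $|w(\xi,\cdot)|\le1-c$.* To see this, let $D(\xi)=S_qf(\xi+\delta)-S_qf(\xi)$. By (17), $D=O(L)$ and $D'\asymp q$ on $Y^0$. Hence
$$\Phi_2-2\Phi_1=\lambda\big(D(\xi)-D(\xi')\big)+o(1).$$
As $\xi'$ crosses an interval of $Y^0$, the main term varies monotonically, at speed $\asymp q$, by a total amount $\asymp1$. On a subinterval of length $c/q$ it therefore stays a definite distance from $2\pi\mathbb Z$. This gives (b).

*Combining the scales.* Since $N$ is good, we can choose $J$ levels with
$$H^i/r\le q_i\le CQH^i/r,\qquad1\le i\le J.$$
Note that $q_J\le CQN/H$. Let $\delta_i,\pi_i,w_i$ be the corresponding objects. Put $\Pi_0=1$ and $\Pi_i(n,n')=\prod_{j\le i}w_j(x_n,x_{n'})$. We claim that
$$\sum_\Omega\mathbf e\,\Pi_{i-1}=\sum_\Omega\mathbf e\,\Pi_i+O(N\ell Q^4/H).\tag{19}$$

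First, $\pi_i^p$ moves only $O(q_iQ\ell)$ pairs out of $\Omega$. So, within the stated error, we may average the summand on the left over $\pi_i$. Next, by (a),
$$|\Pi_{i-1}\circ\pi_i^p-\Pi_{i-1}|\le C\delta_iq_{i-1}Q^2\le CQ^3/H,$$
unless $x_n$ or $x_{n'}$ is within $2\delta_i$ of one of the $O(q_{i-1})$ endpoints from earlier scales. By (14), this exception concerns $O(q_{i-1}QN\delta_i)=O(NQ^2/H)$ indices. For $i=1$ there is no such error. Now (18) gives (19).

*The size of the product.* For $0\le i\le J$, choose a power of two $s_i\asymp rH^{-i-1/2}$. Then $q_is_{i-1}\to\infty$ and $q_is_i\to0$, uniformly in $i\ge1$. Call a set *$i$-dense* if it is a union of dyadic intervals of length $s_i$ and has relative measure at least $c$ in every dyadic subinterval of $I$ of length $s_{i-1}$.

By (D3) and (b), for a small fixed $c>0$ there is an $i$-dense set $X_i\subset Y_i^0$ with the following property. For every $\xi\in X_i$, we have $|w_i(\xi,\cdot)|\le1-c$ on some $i$-dense set $X_i(\xi)$.

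Fix $n$, and let $\mathcal I=\{i:x_n\in X_i\}$. Then
$$|\Pi_J(n,n')|\le\prod_{i\in\mathcal I}\big(1-c\,1_{X_i(x_n)}(x_{n'})\big).$$
As a function of $x_{n'}$, the right side is constant on dyadic intervals of length $s_J$. Integrating from the finest scale upwards, its mean on each dyadic interval of length $s_0$ is at most $(1-c^2)^{|\mathcal I|}$. By (14), an interval of length $s_J\ge1/N$ contains $O(QNs_J)$ of the points $x_{n'}$. Therefore
$$\sum_{n':\,(n,n')\in\Omega}|\Pi_J|\le CQ\ell\prod_{i=1}^J\big(1-c^21_{X_i}(x_n)\big).$$
Summing over $n$ in the same way gives $\sum_\Omega|\Pi_J|\le CQ^2N\ell(1-c^3)^J$. With (19),
$$\Big|\sum_\Omega\mathbf e\Big|\le CN\ell\big(Q^2(1-c^3)^J+JQ^4/H\big)\le N\ell\,Q^{-10}.\qquad∎$$

### 6.4. Proof of Proposition 11

Let $\mathcal G=\{S_Mf\le2\bar fM\}\subset I$. For $\zeta\in\mathbb C$, put $g_\zeta=M^{-1}1_{\mathcal G}\Psi_M(\cdot,\zeta)$, extended by zero to $\mathbb R$. Define
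$$\tilde\Psi(\lambda)=\sum_{0\le n<K}e^{i\lambda t_n}\,\frac1r\int_0^rg_\lambda(x_n+\xi)\,d\xi .$$

**Step 1: $\|\Psi_K-\tilde\Psi\|_{2,\Lambda}\le C\sqrt N/Q$.**

The function $\tilde\Psi$ is the average, over residues $j$ modulo $M$ and over $\xi\in[0,r]$, of
$$\sum_{n<K,\ n\equiv j}e^{i\lambda t_n}\,1_{\mathcal G}(x_n+\xi)\,\Psi_M(x_n+\xi,\lambda).\tag{20}$$
The exponents in the block indexed by $n$ are $1$-separated and lie in $[t_n,t_n+2\bar fM]$. Also $t_{n+M}-t_n\ge M$. So Lemma 6 applies to (20). Since $M\ge M_0$, the coefficients in each block have squared $\ell^2$ norm $O(M)$.

Call $n$ *regular* if $d_M(x_n)\ge2/(ML)$. By (14), there are $O(NQ/L)$ irregular $n$. For regular $n$, (15) and (16) give $x_n+\xi\in\mathcal G$ and $S_M|f'|(x_n+\xi)\le CML$. So the $\xi$-derivative of the regular part of (20) has $L^2(\Lambda)$ norm $O(ML\sqrt N)$. Setting $\xi=0$ in this part costs $O(rML\sqrt N)=O(\sqrt N/Q)$.

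At $\xi=0$, the regular part differs from $\Psi_K$ only by the irregular blocks and at most $2M$ terms at the ends. After averaging over $j$, these terms and the irregular part of (20) have squared norm $O(M+NQ/L)$. This proves Step 1.

Now cover $\Lambda$ by consecutive intervals $W$ of length $1/M$, with left endpoints $\lambda_W$. Put $u_W=u(\lambda_W+i/M)$. By Harnack's inequality, (5), and $N_0\le M\le N$,
$$u_W\le Cu^*(\lambda,1/N)\quad(\lambda\in W),\qquad\sum_W|W|\,u_W\le C.\tag{21}$$

**Step 2: $\|g_\zeta\|_2^2\le Cu_W/M$ whenever $|\zeta-\lambda_W|\le2/M$.**

Let $z_0=\lambda_W+i/M$ and $V=V_{z_0}$. Substitute $\psi=V-e^{iz_0f}V\circ T$ in $\Psi_M$ and sum by parts. On $[0,2\bar fM]$, the function $e^{i(\zeta-z_0)t}$ is $O(1)$ and its derivative is $O(1/M)$. So on $\mathcal G$,
$$|\Psi_M(\cdot,\zeta)|\le C\big(|V|+|V\circ T^M|+M^{-1}S_M(f\,|V\circ T|)\big).$$
By Cauchy–Schwarz and the definition of $\mathcal G$, the square of the last term is at most $CS_M\big((1-e^{-2f/M})|V\circ T|^2\big)$. Integrate and use (3), which also gives $\|V\|_2^2\le CMu_W$. This proves Step 2.

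**Step 3: the Gram kernel.**

Let $\theta_\lambda=r^{-1/2}\sum_{n<K}e^{i\lambda t_n}1_{[x_n,x_n+r]}$. Then $\tilde\Psi(\lambda)=r^{-1/2}\int g_\lambda\theta_\lambda$, and
$$\Gamma(\lambda,\lambda'):=\int\theta_\lambda\overline{\theta_{\lambda'}}=\sum_{|\Delta|\le r}(1-|\Delta|/r)\,\Gamma_\Delta(\lambda,\lambda').$$
For $E\subset W$, let $\|\Gamma\|_E$ be the operator norm of this Hermitian kernel on $L^2(E)$. For any fixed function $g$, we have $\int_E|\int g\theta_\lambda|^2d\lambda\le\|\Gamma\|_E\|g\|_2^2$.

Write $g_\lambda=g_{\lambda_W}+\int_{\lambda_W}^\lambda\partial_\zeta g_\zeta\,d\zeta$. Step 2, Cauchy's estimate and Minkowski's inequality give
$$\int_E|\tilde\Psi|^2\le\frac{C\|\Gamma\|_E\,u_W}{rM}\le CLQ\,\|\Gamma\|_E\,u_W.\tag{22}$$

Define the set of peaks
$$E_W=\{\lambda\in W:|\tilde\Psi(\lambda)|^2>NLu_W/Q^2\}.$$
For $E\subset E_W$, (22) implies
$$|E|\le CQ^3\|\Gamma\|_E/N.\tag{23}$$

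**Step 4: every interval $W'$ of length $2\sqrt L/N$ satisfies $|E_W\cap W'|\le CQ^3/N$.**

Take $E\subset E_W\cap W'$ with $|E|\le\ell/N$. For $\lambda,\lambda'\in E$, every resonant $\Delta$ is $O(1/(N\sqrt L))$. By Lemma 12, the terms with $|\Delta|>1/(NQ)$ contribute at most $|E|NL^{-1/5}\le1$ to $\|\Gamma\|_E$.

The other terms form a kernel $\sum_{n,n'}P_{nn'}e^{i\lambda t_n-i\lambda't_{n'}}$ with $0\le P_{nn'}\le1$. By (14), each row and column of $P$ has $O(1)$ nonzero entries. By Lemma 6, this kernel has bounded norm.

Thus (23) gives $|E|\le CQ^3/N<\ell/N$. So $E_W\cap W'$ has no subset of measure $\ell/N$, and we may take $E=E_W\cap W'$.

**Step 5: the peaks carry little mass.**

Take $E\subset E_W$ with $|E|\le\ell/N$, and fix $\lambda\in E$. A given $\Delta$ is resonant only for $\lambda'$ in an interval of length at most $2\sqrt L/N$. By Step 4 and Lemmas 12 and 13,
$$\int_E|\Gamma(\lambda,\lambda')|\,d\lambda'\le1+\frac{CQ^3}N\sum_\Delta\max_{\lambda'}|\Gamma_\Delta(\lambda,\lambda')|\le C\ell Q^{-7}.$$
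Schur's test gives $\|\Gamma\|_E\le C\ell Q^{-7}$. By (23), $|E|\le C\ell Q^{-4}/N<\ell/N$, so again we may take $E=E_W$. Since $N|W|\asymp\ell LQ$, (22) yields
$$\int_{E_W}|\tilde\Psi|^2\le CQ^{-7}N|W|\,u_W.$$

By (21), the sum over $W$ is $O(NQ^{-7})$. Outside the sets $E_W$, we have $|\tilde\Psi|\le\tau$ if $C_1$ is large enough. Together with Step 1, this proves the proposition. ∎

## 7. End of the proof

By (9) and Proposition 10, every large $N\ge N_0$ satisfies
$$\mathcal E(N)\le Cm^3/L.\tag{24}$$

Now let $N$ be good, with $N\ge N_0L^2$. The weights $\chi_{1,b}e^{-t_b/N}$ in $v^+$ are independent of $\lambda$, nonincreasing in $b$, and at most $e^{-b/N}$. The same holds for the weights in $v^-$, read backwards in time. Apply Abel summation and cut each partial sum into pieces of length at most $N$. This gives
$$|v^\pm(x)|\le\sum_jc_j\,|\Psi_{K_j}(x^{(j)},\lambda)|,\qquad K_j\le N,\quad c_j\ge0,\quad\sum_jc_j\le3,$$
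where $c_j$, $K_j$ and $x^{(j)}$ do not depend on $\lambda$. Proposition 11 therefore gives
$$\|(|v^\pm(x)|-3\tau)_+\|_{2,\Lambda}\le C\sqrt N/Q.$$

Insert the inequality
$$|v^+v^-|\le9\tau^2+(|v^+|-3\tau)_+|v^-|+|v^+|(|v^-|-3\tau)_+$$
into Proposition 10, and use (11). We get
$$N^{-1}|\nabla u|\le Cm^3Q^{-2}u^*+e_1(\lambda),\qquad\|e_1\|_{1,\Lambda}\le\frac{Cm^3}{LQ}.$$
Multiply by $N^{-1}|\nabla u|/u^*$, which is bounded, and integrate. Using Proposition 10 once more,
$$\mathcal E(N)\le Cm^3Q^{-2}\|N^{-1}\nabla u\|_{1,\Lambda}+C\|e_1\|_{1,\Lambda}\le\frac{Cm^6}{LQ}.\tag{25}$$

It remains to integrate over $L\ge L_0=\log N_0$.

* The range $N<N_0L^2$ has length $O(\log L_0)$ in $L$. By (24) it contributes $O((\log L_0)^4/L_0)$.
* The bad $N$ contribute a tail of the convergent integral in Lemma 5.
* By (25), the remaining $N$ contribute a tail of the convergent integral $\int m^6\exp(-m^{1/4})\,dm$.

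All three contributions tend to zero as $N_0\to\infty$, uniformly in $\psi$. This proves Proposition 8 for type (L). With Lemma 3, Theorem 1 follows. ∎

## 8. Proof of Corollary 2

**(1)** By [R, §3], almost every flow in the stated set is, on each minimal component, a special flow over an IET. Its roof has logarithmic singularities with $\kappa\ne0$. Moreover, full-measure sets of IETs correspond to full-measure sets of forms. We only need to check the remainder estimate in (L).

In Morse coordinates, the Hamiltonian is $xy$ and the area form has a smooth density $V$. Up to smooth terms, the passage time at level $s>0$ is
$$\tau_V(s)=\int_s^1V(x,s/x)\,\frac{dx}x.$$
Write $V=V(x,0)+V(0,y)-V(0,0)+xyV_1$, with $V_1$ smooth. Then
$$\tau_V(s)=-V(0,0)\log s+(\text{smooth})+s\,\tau_{V_1}(s).$$
Direct differentiation gives $\tau_{V_1}'=O(s^{-1})$ and $\tau_{V_1}''=O(s^{-2})$. So the remainder has second derivative $O(1/s)$, and the roof is of type (L).

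**(2)** In a sector of a saddle with Hamiltonian $\operatorname{Im}\zeta^n$, $n\ge3$, use the coordinate $\zeta^n=\xi+is$. The passage time is
$$\tau(s)=n^{-2}\int_{-\epsilon}^{\epsilon}V\big((\xi+is)^{1/n}\big)\,(\xi^2+s^2)^{1/n-1}\,d\xi.$$
The term $V(0)$ contributes a positive multiple of $|s|^{2/n-1}$, plus a smooth function. The term $V-V(0)$ contributes $O(|s|^{3/n-3})$ to $\tau''$. Hence $\tau''\sim c|s|^{2/n-3}$ with $c>0$. At a simple saddle, the computation in (1) gives $\tau''\sim cs^{-2}$. So the roof is of type (P), with $\gamma=1-2/n$ for the largest $n$ that occurs. ∎

## References

[AGY] A. Avila, S. Gouëzel, J.-C. Yoccoz, *Exponential mixing for the Teichmüller flow*, Publ. Math. IHÉS 104 (2006), 143–211.

[FFK] B. Fayad, G. Forni, A. Kanigowski, *Lebesgue spectrum of countable multiplicity for conservative flows on the torus*, J. Amer. Math. Soc. 34 (2021); arXiv:1609.03757.

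[FK] B. Fayad, R. Krikorian, *Some questions around quasi-periodic dynamics*, Proc. ICM 2018; arXiv:1809.10375.

[FKU] K. Frączek, A. Kanigowski, C. Ulcigrai, *Singularity of the spectrum of typical minimal smooth area-preserving flows in any genus*, arXiv:2505.13193.

[FS] C. Fefferman, E. M. Stein, *$H^p$ spaces of several variables*, Acta Math. 129 (1972), 137–193.

[FU] G. Forni, C. Ulcigrai, *Time-changes of horocycle flows*, J. Mod. Dyn. 6 (2012), 251–273.

[KL] A. Kanigowski, M. Lemańczyk, *Spectral theory of dynamical systems*, arXiv:2006.11616.

[Ko] A. V. Kochergin, *Mixing in special flows over a shifting of segments and in smooth flows on surfaces*, Mat. Sb. 96(138) (1975), 471–502.

[LL] M. Lorenzo-Laguno, *Lower bounds on mixing rates for a class of mixing flows on surfaces*, arXiv:2606.26197.

[Mon] H. L. Montgomery, *Topics in Multiplicative Number Theory*, Lecture Notes in Math. 227, Springer, 1971.

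[Mou] E. Mourre, *Absence of singular continuous spectrum for certain self-adjoint operators*, Comm. Math. Phys. 78 (1981), 391–408.

[R] D. Ravotti, *Quantitative mixing for locally Hamiltonian flows with saddle loops on compact surfaces*, Ann. Henri Poincaré 18 (2017); arXiv:1610.08743.

[SK] Ya. G. Sinai, K. M. Khanin, *Mixing for some classes of special flows over rotations of the circle*, Funct. Anal. Appl. 26 (1992), 155–169.

[Ti] R. Tiedra de Aldecoa, *Spectral analysis of time changes of horocycle flows*, J. Mod. Dyn. 6 (2012), 275–285.

[U] C. Ulcigrai, *Mixing of asymmetric logarithmic suspension flows over interval exchange transformations*, Ergodic Theory Dynam. Systems 27 (2007), 991–1035.
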